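\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1} (#2)\textbf{.}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{\partial\overline{\partial}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[The Levi problem over normal Stein surfaces]{The Levi problem for finitely sheeted domains\\ over normal Stein surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely sheeted domain over a normal Stein surface, ramified at most over an analytic curve and locally Stein outside a discrete set, becomes Stein once its punctures are filled in. The singularities are arbitrary. The case of one sheet answers a question of Grauert and Remmert and solves the union problem in dimension two.
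\end{abstract}

\maketitle

\section{Introduction and preliminaries}

This paper extends Oka's solution of the Levi problem to finitely sheeted domains over a normal Stein surface $X$, with no convexity assumed over a closed discrete set $A\subset X$. The set $A$ may contain all the singular points.

A holomorphic map $p:Y\to X\smallsetminus A$ is \emph{locally Stein} if every point of $X\smallsetminus A$ has a neighborhood with Stein preimage. A \emph{puncture} over $o\in A$ is a connected component of $p^{-1}(X_0\smallsetminus\{o\})$ which is proper over $X_0\smallsetminus\{o\}$, where $X_0$ is a small neighborhood of $o$. In the situation below, the Grauert--Remmert extension theorem turns a puncture into a normal finite cover of $X_0$ by adding one point. We call this \emph{filling in} the puncture. Holomorphic functions extend to the added point, so a Stein surface has no puncture.

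\begin{thm}\label{main}
Let $X$ be a normal Stein surface, $A\subset X$ a closed discrete set and $\Gamma\subset X$ a closed analytic curve, possibly empty. Let $Y$ be a normal surface and $p:Y\to X\smallsetminus A$ a locally Stein holomorphic map. Assume that the fibers of $p$ have at most $N$ points and that $p$ is locally biholomorphic outside $p^{-1}(\Gamma)$. Then the surface obtained by filling in all punctures of $Y$ is Stein. In particular, $Y$ is Stein if and only if it has no puncture.
\end{thm}

\begin{corollary}\label{cor}
{\rm(a)} An open subset $D$ of a normal Stein surface $X$ has a Stein envelope of holomorphy whenever the domain of existence of $\mathcal O(D)$ over $X_{\rm reg}$ is finitely sheeted.

{\rm(b)} A domain of holomorphy in a normal Stein surface is Stein.

{\rm(c)} An increasing union of Stein open subsets of a two-dimensional Stein space is Stein.
\end{corollary}

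Indeed, take $A=X_{\rm sing}$, after reducing and normalizing in (c). Each of these domains is locally Stein over $X_{\rm reg}$, and those in (b) and (c) have no isolated boundary point.

\begin{remark}
Locally Stein unramified domains are Stein over a Stein manifold \cite{DG60}, and also over a Stein space with isolated singularities \cite{AN64,CD07}. The latter results assume local Steinness at the singular points, which is the main thing to be proved here. For unramified domains over $\C^n$, Grauert and Remmert \cite{GR56} removed this assumption over a thin set. Complements of curves in normal Stein surfaces were treated by Simha \cite{Sim63}.

Part (b) answers a question of \cite{GR56}, and (c) is Conjecture~2 of Col\c toiu \cite{Col09}. Col\c toiu and Tib\u ar \cite{CT09} had shown that such unions have the discrete disk property. Statements (c) and, for relatively compact domains, (b) are also claimed in \cite{Ala21}. We do not use that paper, and the union problem is still treated as open in \cite{KO26}. Part (a) is a partial answer to another question of \cite{Col09}.

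The hypothesis on $\Gamma$ cannot be dropped, by Forn\ae ss's ramified counterexample \cite{For78}. The theorem also fails in dimension three, as shown by the complement of the plane $x=z=0$ in the cone $xy=zw$.
\end{remark}

Near a singular point there is no boundary distance with a plurisubharmonic (psh) logarithm. We replace it by a solution $\psi$ of a Monge--Amp\`ere equation which is homogeneous up to a very small error. An integrated Bochner inequality shows that the sublevel sets of $\psi$ are uniformly thick. Hulls which approach the singular point are then surrounded by Hartogs and Reinhardt domains, and these assemble into a puncture. We use three known results.

\begin{proposition}[\cite{CY80}]\label{CY}
Let $\Omega$ be a smooth, relatively compact, strictly pseudoconvex open set in a Stein manifold of dimension two, and let $dV$ be a smooth positive volume form on $\overline\Omega$. There is a smooth strictly psh function $\psi$ on $\Omega$, tending to $+\infty$ at $\partial\Omega$, such that $(i\ddbar\psi)^2=e^\psi dV$ and $i\ddbar\psi=O(e^{2\psi/3})$.
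\end{proposition}

\begin{proposition}[\cite{CT03}]\label{CT}
Let $X_0$ be a small Stein representative of a normal surface singularity $o$. If $\pi_1(X_0\smallsetminus\{o\})$ is infinite, the universal cover of $X_0\smallsetminus\{o\}$ is Stein.
\end{proposition}

\begin{lemma}[\cite{Ahl38}]\label{Ahl}
Let $B$ be an unramified domain over the disk $\{|y|<1\}$, and let $d(b)$ be the radius of the largest univalent disk centered at $b$. Put
\[
\mu=\log\frac{1-|y|^2}{2d\log(e^2/d)} .
\]
Then $\mu<0$ where $d=1-|y|$, and $\Delta\mu\ge4(e^{2\mu}-1)$ weakly where $\mu>0$.
\end{lemma}

This expresses the fact that $|dy|/(d\log(e^2/d))$ is supported at each point by the Poincar\'e metric of a punctured disk.

We detect Steinness through local maximum sets, as in \cite{Slo86}. Let $Y$ be a complex space with a smooth strictly psh function, and let $L\subset Y$ be compact. A compact set $Z$ is a \emph{maximum set outside $L$} if no continuous strictly psh germ at a point of $Z\smallsetminus L$ has a local maximum on $Z$ at that point. By perturbation and local regularization, the \emph{local maximum principle} then holds: a psh function near a compact set $Z'\subset Z\smallsetminus L$ attains its maximum over $Z'$ on the boundary of $Z'$ in $Z$.

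\begin{lemma}\label{criterion}
If, for each compact $L$, all maximum sets outside $L$ lie in one compact subset of $Y$, then $Y$ is Stein.
\end{lemma}

\begin{proof}
For a compact $K\supset L$, let $\widehat L_K\subset K$ be the hull of $L$ with respect to continuous psh functions near $K$. It contains every maximum set outside $L$ which lies in $K$.

It is itself a maximum set. Otherwise there are a point $z\in\widehat L_K$, a neighborhood $D$ of $z$ missing $L$, and a strictly psh $u$ near $\overline D$ with $u(z)>0$ and $u<0$ on $\widehat L_K\cap\partial D$. Choose a psh function $u_1\ge0$ near $K$ which vanishes on $L$ and is positive on $K\cap\partial D\cap\{u\ge0\}$. For large $C$, the function $\max(Cu_1,u)$ on $D$ glues with $Cu_1$. This contradicts $z\in\widehat L_K$.

The closure $\widehat L$ of $\bigcup_K\widehat L_K$ is again a compact maximum set, so $\widehat L=\widehat L_K$ for all large $K$. By \cite{Nar62}, $\widehat L$ has relatively compact Stein neighborhoods and is holomorphically convex in each of them. Hence $Y$ is exhausted by Stein open sets, each Runge in the next.
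\end{proof}

Theorem \ref{main} reduces to the following local statement. Here $X_0$ is the intersection of a local embedding of $(X,o)$ with a small ball, rescaled to $\{|z|<1\}$.

\begin{thm}\label{local}
Let $p:R\to X_0\smallsetminus\{o\}$ be an unramified, locally Stein domain with at most $N$ sheets and no puncture, and let $L\subset R$ be compact. Then the projections of all maximum sets outside $L$ avoid a fixed neighborhood of $o$.
\end{thm}

\begin{proof}[Theorem \ref{local} implies Theorem \ref{main}]
Assume $X$ connected. Choose $f\in\mathcal O(X)$, $f\ne0$, vanishing to order one along each component of $\Gamma$. Enlarge $A$ by the singular points of $X$ and of $\{f=0\}$. Over the added points, local Steinness shows that filling in the punctures restores $Y$. Now pull back by the finite cover $\{w^{N!}=f\}$ and normalize. Away from $A$ the map $p$ has local form $(x^e,y)$ with $e\le N$, so this removes the ramification. It commutes with filling in punctures, and Steinness descends under finite surjections. We may thus assume that $Y$ is an unramified domain over the manifold $X\smallsetminus A$.

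Let $\overline Y$ be the filled surface. A strictly psh function on $X$, pulled back and slightly modified near the added points, is strictly psh on $\overline Y$. Fix a compact $L\subset\overline Y$. All maximum sets $Z$ outside $L$ project into a fixed open set $X'\Subset X$.

Following \cite{Hir74}, choose holomorphic vector fields $\chi_1,\dots,\chi_m$ on $X$ which vanish on $A$ and span the tangent bundle on $\overline{X'}\smallsetminus A$. Scale them so that the time one flow of $\sum a_k\chi_k$ is defined on $\overline{X'}$ for $|a|\le1$. Let $e^{-v(z)}\le1$ be the radius of the largest ball in the $a$-space over which this flow lifts from $z$. By Oka's theorem $v$ is psh. It vanishes near the added points. Over compact subsets of $X'\smallsetminus A$ it differs by a bounded amount from $-\log$ of the boundary distance. Since the number of sheets is finite, its sublevel sets are relatively compact over such subsets.

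On $Z$ we have $v\le\max_Lv$. This confines $Z$ away from $A$. Near a point of $A$, the filled punctures are proper over $X_0$. Theorem \ref{local} applies to the remaining components, with $Z$ cut along $|z|=1/2$. Lemma \ref{criterion} concludes the proof.
\end{proof}

Suppose that $\pi_1(X_0\smallsetminus\{o\})$ is finite. Then the universal cover is a punctured Stein neighborhood of $0\in\C^2$. An unramified domain over it which is locally Stein and has no puncture is Stein \cite{GR56}. So $R$ is Stein, and Theorem \ref{local} holds. \emph{From now on this group is infinite.}

\section{A plurisubharmonic function with uniform estimates}

Resolve the singularity on a slightly larger representative. We get a surface $\widetilde X$ with a simple normal crossing exceptional divisor $E=\bigcup E_i$. Fix a hermitian metric $\omega_0$ on $\widetilde X$.

We choose finitely many charts $(x,y)$ centered on $E$, each defined near the closed unit bidisk and lying over $X_0$, such that the bidisks of radius $1/16$ cover $E$. There is one \emph{nodal} chart at each node, where $E=\{xy=0\}$, and these are disjoint. In the other, \emph{regular}, charts we have $E=\{x=0\}$. They miss the nodal bidisks of radius $1/32$.

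We may take $x=f_1/f_0$ and $y=f_2/f_0$ with $f_k\in\mathcal O(\widetilde X)$. Indeed, there is an exceptional divisor $D=\sum m_iE_i$, $m_i>0$, such that $\mathcal O(-D)$ is positive and $\mathcal O(-D)$, $\mathcal O(-D-E_i)$ are globally generated. Every affine line of a chart then lies in a curve $\{f_a=0\}$, where $f_a=\sum a_kf_k$ and $|a|=1$. We normalize so that $|f_a|\le1$.

Let $t_i=-\log|s_i|^2$, where $s_i$ is the canonical section of $\mathcal O(E_i)$. The metrics are chosen so that, in a nodal chart, two of these functions are $-\log|x|^2$ and $-\log|y|^2$ and the others vanish. The \emph{depth} is
\[
\tau=\Big(\sum t_i^2\Big)^{1/2}
\]
near $E$, extended as a smooth positive function elsewhere.

For a point $z$ over $|x|,|y|\le1/2$, let $P(z,\delta)$ be the polydisk centered at $p(z)$ with radii
\[
\big(\delta|x|,\ \delta\tau^{-2}\big)\ \text{ (regular chart)},\qquad
\big(\delta(t_i/\tau)^2|x|,\ \delta(t_j/\tau)^2|y|\big)\ \text{ (nodal chart)}.
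\]
We use these polydisks only at large depth.

\begin{proposition}\label{psi}
There is a smooth psh function $\psi\ge0$ on $R$ with the following properties.

{\rm(a)} For every $\lambda$ there are $\lambda'$ and $\delta>0$ such that, whenever $\psi(z)\le\lambda$, the polydisk $P(z,\delta)$ lifts through $z$ into $\{\psi<\lambda'\}$.

{\rm(b)} $\displaystyle\int_Re^{-2\psi}\,i\partial\psi\wedge\dbar\psi\wedge\omega_0<+\infty$.
\end{proposition}

\step{1}{A metric whose curvature loss is of order $1/\tau$}
Let $g$ be a smooth metric on $T_{\widetilde X}(-\log E)$, equal to $|dx/x|^2+|dy/y|^2$ in nodal charts. The field $x\partial_x$ defines a canonical section of this bundle along $E_i=\{x=0\}$. Extend it to a smooth section $e_i$, equal to $x\partial_x$ in the nodal charts on $E_i$. Define a hermitian metric $h$ on $\widetilde X\smallsetminus E$ by requiring that, near $E$, covectors have norm
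\[
|\zeta|_h^2=\tau^{-4}\Big(|\zeta|_g^2+\sum t_i^4|\zeta(e_i)|^2\Big).
\]
After rescaling $P(z,1/2)$ to the unit bidisk, $h$ is uniformly equivalent to the euclidean metric. The curvature of $h$ is bounded by a power of $\tau$.

\begin{lemma}\label{metric}
There is a smooth function $w\ge2$, comparable to $\tau$, such that $\omega=-i\ddbar w$ satisfies $\omega_0\le\omega\le Cg$ and $\omega\ge w^{-C}h$. Moreover, if $\zeta$ is a germ of holomorphic $1$-form and $\zeta(v)=0$ at a point, then at that point
\begin{equation}\label{curv}
\ddbar|\zeta|^2_h(v,\bar v)\ge-C_0\,w^{-1}|v|_\omega^2\,|\zeta|_h^2 .
\end{equation}
\end{lemma}

\begin{proof}
Consider a nodal chart, with indices $1,2$, and write $\zeta=\zeta_1dx/x+\zeta_2dy/y$. Put $u_k=\partial t_k(v)/t_k$, $\theta_k=t_k^2/\tau^2$ and
\[
m=\theta_1|u_1|^2+\theta_2|u_2|^2,\qquad\gamma(v)=\theta_1\theta_2|u_1-u_2|^2 .
\]
On $v$ we have $\ddbar\log t_k=-|u_k|^2$ and $\ddbar\log\tau^{-4}=4m-8\gamma$. Apply $\ddbar(e^b|f|^2)\ge e^b|f|^2\ddbar b$, valid for holomorphic $f$, to each term of $|\zeta|_h^2$. With $\eta_k=|t_k\zeta_k|$, this gives
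\[
\ddbar|\zeta|_h^2\ge-8\gamma|\zeta|_h^2+4\tau^{-2}\sum\theta_k\eta_k^2(m-|u_k|^2).
\]
The relation $\zeta(v)=0$ gives $\eta_1|u_1|=\eta_2|u_2|$. The last sum therefore equals
\[
-\theta_1\theta_2(\eta_1^2-\eta_2^2)(|u_1|^2-|u_2|^2)=\theta_1\theta_2(\eta_1|u_2|-\eta_2|u_1|)^2\ge0 .
\]

In a regular chart on $E_1$, write $\zeta=\zeta_1dx/x+\zeta_2dy$. Then
\[
|\zeta|_h^2=(t_1/\tau)^4|\zeta_1|^2+\tau^{-4}|\zeta|^2_{g'},
\]
where the matrix of $g'$ is a smooth positive function of $y$, up to a term which is $O(\tau^4|x|)$ together with its derivatives along $x\partial_x$ and $\partial_y$. The curvature of $g'$ is thus $O(|dy|^2+\tau^{-4}g)$. Since $\zeta(v)=0$, we have $|dy(v)|^2|\zeta|_g^2\le C|v|_g^2|\zeta_1|^2$. Since $\tau^2-t_1^2$ is smooth, the Hessians of $\log(t_1/\tau)$ and $-\log\tau$ are at least $-C(\tau^{-1}\omega_0+\tau^{-4}g)$. Hence
\[
\ddbar|\zeta|_h^2(v,\bar v)\ge-C\big(\tau^{-1}|v|^2_{\omega_0}+\tau^{-4}|v|_g^2\big)|\zeta|_h^2 .
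\]

Finally, choose a smooth function $f$ with $-i\ddbar(\sum m_it_i+f)\ge c\,\omega_0$ off $E$. We have $i\ddbar\tau\ge-C\omega_0$ everywhere, and $i\ddbar\tau=\tau\gamma$ in nodal charts. For large $C_1$ and a suitable additive constant, the function $w_1=C_1(\sum m_it_i+f)-\tau$ is comparable to $\tau$ and satisfies $-i\ddbar w_1\ge\omega_0+\tau\gamma$. Here $\gamma$ is taken to be $0$ outside the nodal charts. Put $w=w_1+\sqrt{w_1}$. Then
\[
\omega\ge\omega_0+\tau\gamma+\tfrac14w_1^{-3/2}\,i\partial w_1\wedge\dbar w_1 .
\]
As $g\le C(\omega_0+\tau^2\gamma+|\partial w_1|^2)$, we also get $\omega\ge c\,\tau^{-3/2}g$. The lemma follows.
\end{proof}

\step{2}{The equation}
Let $v\ge0$ be the psh function constructed from vector fields in Section~1, and put $\rho=v-\log(1-|z|^2)$. Its sublevel sets are relatively compact in $R$ at bounded depth. We solve
\begin{equation}\label{MA}
S^2=Fe^\psi h^2,\qquad S=i\ddbar\psi,
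\end{equation}
where $F=\sum\chi_k^4>0$ is a locally finite sum of fourth powers of cut-off functions. Put $K=w^C+2|i\ddbar\log F|_h$, with $C$ large. By taking the $\chi_k$ small in $C^2$ norm, we can make $F+K\sqrt F$ smaller than any given positive continuous function. We require
\begin{equation}\label{small}
Fe^{\rho+1}h^2\le(i\ddbar|z|^2)^2,\qquad F+K\sqrt F\le e^{-w^2}.
\end{equation}

Let $Q=\tr_hS$ and $\Delta_S=\tr_Si\ddbar$. Every solution of \eqref{MA} satisfies the following form of the Aubin--Yau inequality \cite{Yau78}:
\begin{equation}\label{AY}
\Delta_S\log Q\ge-C_0w^{-1}\tr_S\omega-K/Q .
\end{equation}
Indeed, $Q$ is the squared norm of the holomorphic section $\mathrm{id}:(T,h)\to(T,S)$. Let $\lambda_1,\lambda_2$ be the eigenvalues of $S$ in an $h$-orthonormal eigenbasis. The Bochner formula gives
\[
Q\,\Delta_S\log Q\ge-\tr_h\mathrm{Ric}(S)+\sum_{k,l}\frac{\lambda_l}{\lambda_k}R^h_{k\bar kl\bar l}.
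\]
The terms with $k\ne l$ are controlled by \eqref{curv}. By \eqref{MA}, the sum of the other terms is at least $-K$.

Let $\widehat R$ be the pull-back of $R$ to the universal cover of $X_0\smallsetminus\{o\}$. It is Stein, by Proposition \ref{CT} and \cite{DG60}. Exhaust it by smooth strictly pseudoconvex sets, and let $\psi_k$ be the solutions of \eqref{MA} given by Proposition \ref{CY}. By the maximum principle and \eqref{small}, they decrease and satisfy $\psi_k\ge\rho$.

The function $\log Q-\psi_k-C_2\log w$ has an interior maximum. If $C_2\ge C_0+1$, inequality \eqref{AY} gives $w^{-1}\tr_S\omega\le2+K/Q$ at that point. Since $\tr_Sh=Q/(Fe^{\psi_k})$, it follows that $Q\le w^Ce^{\psi_k}$ there, with $C$ independent of $C_2$. Taking $C_2\ge C$, we get everywhere
\begin{equation}\label{poly}
Q\le w^{C_2}e^{\psi_k}.
\end{equation}
By the standard interior estimates, $\psi_k$ converges smoothly to a solution $\psi\ge\rho$ satisfying \eqref{poly}. It is the largest solution on $\widehat R$. So it is invariant under deck transformations and descends to $R$.

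\step{3}{Integral estimates}
For the homogeneous equation in $\C^n$, it is classical that the density of $S$ is log-subharmonic along the leaves (cf.\ \cite{BB79}). We absorb the curvature loss by integrating a small power of this density.

Let $0\le q\le\min(1,1/(2C_0))$, and put $\Phi=Q^qe^{-2\psi}$ and $\Phi_\varepsilon=\Phi e^{-\varepsilon w}$. We have $Q\ge\sqrt{Fe^\psi}$, and $-w$ is psh. So \eqref{small}, \eqref{AY} and \eqref{poly} give
\begin{equation}\label{current}
i\ddbar\Phi_\varepsilon\wedge S\ge-\frac1{2w}\Phi_\varepsilon\,S\wedge\omega-C\omega_0^2 .
\end{equation}
By \eqref{poly}, $\Phi_\varepsilon$ tends to $0$ at infinity in $R$, and $\Phi_\varepsilon S\wedge\omega$ is integrable. On the left of \eqref{current} we may replace $\Phi_\varepsilon$ by the compactly supported function $(\Phi_\varepsilon-\eta)_+$. Multiply by $w$, integrate by parts and let $\eta\to0$. This yields
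\[
\int_R\Phi_\varepsilon S\wedge\omega\le\frac12\int_R\Phi_\varepsilon S\wedge\omega+C,
\qquad\text{hence}\qquad\int_R\Phi\,S\wedge\omega\le2C .
\]

Take $q=0$. The function $\psi_\varepsilon=\psi+\varepsilon w$ is an exhaustion, and $i\ddbar\psi_\varepsilon\le S$. Integrate $(e^{-2\psi_\varepsilon}-\eta)_+\,i\ddbar\psi_\varepsilon\wedge\omega$ by parts and apply Fatou's lemma. This proves (b).

Now fix $q>0$, and multiply \eqref{current} by $\varphi_a=-\log|f_a|^2$ instead of $w$. We obtain
\[
2\pi\int_{\{f_a=0\}}\Phi S\le\int_R\frac{\varphi_a}{2w}\,\Phi\,S\wedge\omega+C .
\]
For any constant $b$, the part of the last integral where $\varphi_a\le bw$ is bounded. Elsewhere \eqref{poly} gives $\Phi S\wedge\omega\le e^{Cw}\omega_0^2\le|f_a|^{-2C/b}\omega_0^2$. The $f_a$ form a compact family of nonzero functions, so a small negative power of $|f_a|$ is uniformly integrable. Choosing $b$ large, we get
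\begin{equation}\label{lines}
\int_{\{f_a=0\}}Q^qe^{-2\psi}S\le C\qquad\text{for all }a .
\end{equation}

\step{4}{Proof of (a)}
Rescale $P(z,1/2)$ to the unit bidisk. Let $B\subset R$ be the preimage of the unit disk of a line through the center. By \eqref{lines}, the function $\eta=e^{-2\psi}\Delta\psi$ on $B$ is bounded in $L^{1+q}$, uniformly in $z$ and in the line.

Put $\kappa=q/4$. Let $u\le0$ vanish on the unit circle and solve $\Delta u=\sum\eta^{1/(1-\kappa)}$, the sum being taken over the sheets. Since $(1+q)(1-\kappa)>1$, we have $u\ge-C$. With $\mu$ as in Lemma \ref{Ahl}, put $\phi=\kappa(\mu-1)+u$.

On $\{\phi>\psi\}$ we have $\mu>1$. Because $\psi\ge\rho$ and $\kappa<1$, this set is relatively compact in $B$. On it, Young's inequality gives
\[
\Delta\psi\le\eta e^{2\kappa\mu}\le\kappa e^{2\mu}+\eta^{1/(1-\kappa)}\le\Delta\phi .
\]
So the set is empty, and $\psi(z)\ge\kappa\mu(z)-C$. Thus $\psi(z)\le\lambda$ implies that a ball of radius depending only on $\lambda$ lifts through $z$.

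Let $D$ be a disk of radius $r$ centered at $z$ in this ball. Suppose that $\psi\ge\lambda'$ at some point of $\frac12D$. By the maximum principle, $\{\psi\ge\lambda'\}$ joins that point to $\partial D$. By Beurling's projection theorem, this set has harmonic measure at least an absolute constant $c_0$, seen from $z$. On $D\cap\{\psi<\lambda'\}$ we have $\Delta\psi\le e^{2\lambda'}\eta$. The Green potential of the right hand side is at most $1$ if $r$ is small in terms of $\lambda'$. Hence $\lambda+1\ge c_0\lambda'$, which is false for large $\lambda'$. Proposition \ref{psi} is proved. \qed

\section{Proof of the local theorem}

Suppose that there are maximum sets outside $L$ of arbitrarily large depth. We shall produce a puncture.

All these sets $Z$ lie in $\{\psi\le\lambda_0\}$, where $\lambda_0=\max_L\psi$. By Proposition \ref{psi}(a), we can choose $\lambda_1<\lambda_2$ and $\delta$ with the following properties. The polydisks $P(z,\delta)$ around $\{\psi\le\lambda_0\}$ lift into $\{\psi<\lambda_1-1\}$. Those around $\{\psi\le\lambda_1\}$ lift into
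\[
W=\{\psi<\lambda_2\}.
\]
Those around $W$ lift into $R$. Put $W_1=\{\psi<\lambda_1\}$.

A \emph{column} over $E_i$ is a chart in which $E_i=\{x=0\}$; a nodal chart gives two columns. In a column we write $\xi=-\log|x|^2=t_i+O(1)$, and in a nodal column also $s=-\log|y|^2$. Disks in the base are measured in the coordinate $y$ for a regular column, and in $\log y$ for a nodal one. Let $U_i$ be the union of the closed bidisks of radius $1/16$ of the columns over $E_i$.

We use large constants $\Lambda$, $r$, $t_0$, chosen in this order and independent of $Z$. Let $t_*=t_*(Z)$ be the supremum of $t_0$ and of all $t$ for which some connected subset of $Z$, lying over one $U_i$, contains points of depths $t$ and $\Lambda t$. Then each $z\in Z$ over $U_i$ has an open and closed neighborhood $\nu$ in $Z\cap p^{-1}(U_i)$ such that
\begin{equation}\label{nu}
\tau\le2\Lambda\max(\tau(z),t_*)\quad\text{on }\nu .
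\end{equation}

We shall often use Harnack's inequality in the following form. Let $G\ge0$ be superharmonic on a disk, and fix a compact subdisk. The infimum of $G$ on any disk of radius $\epsilon$ in that subdisk is at most $C\log(e/\epsilon)$ times its infimum on the subdisk.

\step{1}{Large vertical disks}

\begin{lemma}\label{vertical}
Fix $k$ and $r$, and let $t_0$ be large enough. Let $z\in Z$ lie over a point $(x,y)$ of a column, with $|y|\le1/4$, $\tau(z)\ge t_*/k$ and $\xi(z)\ge\tau(z)/k$. Then the map $\sigma\mapsto(e^\sigma x,y)$, $|\sigma|\le r$, lifts through $z$ into $W_1$.
\end{lemma}

\begin{proof}
Let $r'$ be large, and let $\varrho\le r'$ be the radius of the largest such disk which lifts into $W_1$. The function $u=\log(r'/\varrho)$ is psh, by Hartogs' theorem. On $\nu$ we have $\tau\le T=2\Lambda k\tau(z)$. The pluriharmonic function
\[
\ell=\frac{\xi-\xi(z)/2}{2T}
\]
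satisfies $\ell\le1$ on $\nu$ and $\ell(z)\ge c'=1/(8\Lambda k^2)$.

On $\nu\cap\{\ell\ge0,\ |y|\le1/2\}$ the ratio $\xi/\tau$ is bounded below. So $\varrho\ge\delta'$ there, with $\delta'$ independent of $r'$. Put $M=\log(r'/\delta')$. Let $G(y)$ be the maximum of $M$ and of the values of $u+M\ell$ on the part of this set lying over $y$. We have $u+M\ell\le M$ where $\ell=0$. By the local maximum principle, $G$ is therefore subharmonic on $\{|y|<1/2\}$. In a nodal column it is constant near $0$. Also $M\le G\le2M$.

Let $1/3<|y|<1/2$ and $G(y)>M$. Then some lifted vertical disk over $y$, of radius less than $r'$ and centered on $Z$, has a boundary point where $\psi=\lambda_1$. A disk larger by a fixed amount still lifts into $R$. In it, $\psi<\lambda_1-1$ on a disk of fixed size. By the maximum principle, $\psi\ge\lambda_1$ on a continuum of fixed diameter. Hence the Dirichlet integral of $e^{-\psi}$ on the part of $R$ over $y$ where $\xi\ge\xi(z)/4$ is at least $c(r')>0$.

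By Proposition \ref{psi}(b), the area of the set of these $y$ tends to $0$ as $t_0\to\infty$. So $G\le M+1$ on $\{|y|\le1/4\}$ for large $t_0$. It follows that $\varrho(z)\ge\delta'e^{c'M-1}$, which exceeds $r$ when $r'$ is large.
\end{proof}

\step{2}{Leaves and towers}
This step concerns only $W$. The part of $W$ over $\{|x|,|y|<1/4\}\smallsetminus E$ in a column is Stein. Let $W^\circ$ be the open subset of points through which the circle $\theta\mapsto(e^{i\theta}x,y)$ lifts. If $N$ turns lift, the lift closes up. A \emph{leaf} is a connected component of $W^\circ\cap\{y=\mathrm{const}\}$. It is a finite cover of an annulus $\alpha<\xi<\beta$. The space $B$ of leaves is \'etale over the base.

\emph{The space $B$ is Hausdorff, $\alpha$ is subharmonic on it, and $\beta$ is superharmonic or $+\infty$.} To see this, take two points of $W^\circ$ over the same $y$. Suppose that they have product neighborhoods, over one disk, which are joined by leaves over an open subset of that disk. A holomorphic function on $W$ has Laurent expansions in a root of $x$ on these two neighborhoods. Their coefficients agree by the identity principle, so the function extends to the region between them. By Steinness this region lifts to $W$, and the two points lie on one leaf. The same extension argument and Hartogs' theorem on radii of convergence give the assertions on $\alpha$ and $\beta$.

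In a nodal chart, consider likewise the points through which the torus lifts. We call the components of this set \emph{Reinhardt regions}. By Laurent expansion in two variables, each is a finite cover of a Reinhardt domain which is convex in $(t_i,t_j)$.

Let $V_i$ be a thin neighborhood of $E_i$ with the nodal pieces $\{s>s_0\}$ removed, where $s_0=\log32^2$. For $T$ above a fixed large constant, a \emph{shell} at level $T$ is a compact component of $W\cap p^{-1}(V_i\cap\{t_i=T\})$. It is a finite cover of this level set, and its boundary consists of tori. A \emph{tower} is a maximal continuous family of shells whose levels fill an interval of length greater than $1$. Let $b(P)$ be the infimum of the levels of a tower $P$. A given level belongs to at most $n_0$ towers, where $n_0$ is $N$ times the number of curves $E_i$. In particular, only finitely many towers meet a bounded range of levels.

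The leaves through $P$ form disks in $B$ for a regular column. For a nodal column they form annuli, one for each boundary component of $P$. We extend each annulus in $B$, as a covering of a round annulus, as far as possible in the direction of increasing $s$. These disks and maximal annuli are the \emph{sheets} of $P$. A point is \emph{attached} to $P$ if its leaf lies on a sheet of $P$. This is an open condition. We need two remarks about it.

\emph{A point is attached to at most one tower over $E_i$.} Indeed, two towers with a common leaf have a common sheet. The region between their shells then lifts over that column. So they have common leaves in the overlapping columns. By connectedness the whole region between them lifts, and they coincide.

\emph{For points of $Z$ as in Lemma \ref{vertical}, and towers with a level comparable to $\tau(z)$, attachment does not depend on the column over $E_i$.} Indeed, between $z$ and that level, the vertical lines of two columns are exponentially close in the base direction. The polydisks around $W$ have base radius at least $\delta\tau^{-2}$. So if one vertical annulus lifts to $W$, the other lifts to $R$. Its two boundary circles are in $W$, so it lies in $W$ by the maximum principle.

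Two boundary components of towers, over $E_i$ and $E_j$, are \emph{matched} if they lie in the same Reinhardt region. The towers are then \emph{neighbors}. By convexity and the first remark, a boundary component has at most one partner. A tower is \emph{complete} if all its boundary components are matched.

\begin{lemma}\label{bottom}
Let $P$ be complete and $t$ large. Suppose that $\alpha\le t$ on a disk of radius $t^{-3}$ in a sheet of $P$, lying over $|y|\le1/8$ and, in the nodal case, over $s\le t$. Then $b(P)\le Ct$. In particular $b(P')\le Cb(P)$ for complete neighbors $P,P'$.
\end{lemma}

\begin{proof}
Let an annulus of $P$ be matched with a tower having a level $T'$. By convexity of the Reinhardt region, the annulus extends to $s=T'$, and $\alpha\le s_0$ on that circle. Replace $\alpha$ by $\max(\alpha,s_0+1)$, cut the annulus there, and continue $\alpha$ as a constant to fill in a disk. If the given disk lies beyond the cut, use a disk at the cut instead.

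Now $b(P)+C-\alpha$ is nonnegative and superharmonic on boundedly many disks. By the definition of $b(P)$, we may assume that it is at most $2C$ somewhere over the bidisks of radius $1/16$. Harnack's inequality propagates this bound from sheet to sheet, because failure of the region above a level to lift over a disk is independent of the column, up to a small enlargement. On the given disk we obtain $b(P)-t\le C(t+\log t)$.

For the last assertion, the annulus of $P'$ matched with $P$ has $\alpha\le s_0+1$ near $s=b(P)+1$.
\end{proof}

\step{3}{Deep points are attached to towers}

\begin{lemma}\label{attach}
There is $c>0$, depending only on $N$ and the charts, such that the following holds for large $r$ and $t_0$. Let $z\in Z$ satisfy $t=\tau(z)\ge t_*/2$ and $t_i(z)\ge ct$.

{\rm(i)} The point $z$ is attached to a tower $P$ over $E_i$ which has a level $T$ with $t_i(z)-C\le T\le5\Lambda t$.

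{\rm(ii)} Each annulus of $P$, at a node $E_i\cap E_j$, carries a point of $Z$ with $T/2\le t_i\le T+C$ and $t_j=2cT$.

{\rm(iii)} If also $t_j(z)\ge ct$ for some $j\neq i$, then $z$ lies in the Reinhardt region of the boundary component corresponding to its annulus.
\end{lemma}

\begin{proof}
Take $\nu$ as in \eqref{nu}, and put $u=ct/10$. Lemma \ref{vertical} applies to all points of $\nu$ with $\xi\ge u$, so they lie in $W^\circ$. For a leaf $b$, let $a(b)$ be the maximum of $u$ and of the values of $\xi$ on $\nu\cap b$. By the local maximum principle, $a$ is subharmonic on $B$.

\smallskip
\noindent\emph{Local claim.} Let $H\ge1$ be fixed and $T\ge2u$. Let $b$ be a leaf over $|y|\le1/8$, and let $D$ be the disk of radius $1/10$ around its base point. Suppose that $a(b)\ge T-H$, and that $a\le T+H$ on the component of $b$ over $D$. Then, for large $r$ and $t_0$, the disk $\frac12D$ lifts to $B$ through $b$. On this lift, $\alpha<T-r/2$ and $\beta>T+r/2$, and $\sup a\ge T-C_\epsilon H$ on every disk of radius $\epsilon$.

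\smallskip
To prove this, rescale $D$ to the unit disk and put $G=T+H-a\ge0$ on the component. Let $B_\nu$ be the set of its leaves which meet $\nu\cap\{\xi\ge u\}$. It is proper over $D$. The circles through these points of $\nu$ lie in $W_1$, so $d\ge\min(t^{-3},1-|y|)$ on $B_\nu$. Hence the function $\mu$ of Lemma \ref{Ahl} is at most $3\log t$ on $B_\nu$, and negative near $\partial D$.

Put $\kappa=(4\log t)/u$. The function $\mu-\kappa G$ is negative at the points near $B_\nu$ where $a=u$. A positive maximum of it on $B_\nu$ would thus be a local maximum in $B$. This is impossible, since the function is strictly subharmonic where $\mu>0$. So $\mu\le\kappa G$ on $B_\nu$.

As $\kappa\to0$ with $t$, every leaf over $\frac34D$ where $G$ is bounded is the center of a univalent disk of fixed radius. By Harnack's inequality, $G\le CH$ somewhere in each fixed small part of that disk. A bounded number of repetitions lifts $\frac23D$. By Cartan's minimum modulus estimate, the lift of $\frac12D$ is surrounded by a circle on which $G\le CH$. On that circle Lemma \ref{vertical} gives $\alpha\le T+H-r$ and $\beta\ge T-CH+r$. The maximum principle finishes the proof of the claim.

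\smallskip
Call a tower \emph{adapted, of height} $T\ge2u$, if it has the level $T$ and satisfies two conditions on its sheets over $V_i\cap\{|y|\le1/8\}$. First, $a\le T+C_3$. Second, $\sup a\ge T-C_3$ on every disk of a fixed small radius. The constant $C_3$ is chosen below. On an annulus of an adapted tower, let $\phi(s)$ be the maximum of $a$ on the circle over $s$. This function is convex, and it is within $C_3$ of $T$ at two fixed values of $s$. So $\phi'\ge-C_4$ for $s\ge s_0-1$, with $C_4$ depending on $C_3$.

\emph{We show that every point of $\nu$ with $t_i\ge3u$ is attached to an adapted tower.} Call a point or a leaf \emph{free} if it is not so attached, and suppose that a free point with $t_i\ge3u$ exists. Choose a smooth function $f$ on $\widetilde X$, equal to $|x|^2+|y|^2$ in the nodal charts. Let $z_0$ maximize $t_i+f$ on the compact set of free points of $\nu$ with $t_i\ge2u$, and put $T=t_i(z_0)$. Then $a\le T+C_5$ on all free leaves, where $C_5$ depends only on the charts.

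Consider an annulus of an adapted tower which ends at some $s=s_1$. The limits at $s_1$ of its points in $\nu$ are free, since overlapping annuli coincide. Hence $\phi(s_1)\le T+C_5$, and $a\le T+C_5+C_4$ within distance $1$ of the end. This holds for all such annuli. A component of $B$ over a base disk is either a full disk in a sheet, or consists of free leaves and of leaves within distance $1$ of an end. In the second case $a\le T+C_5+C_4$ on it.

Suppose that $\phi(s_1)\ge T-H$ for a fixed $H$. We can then apply the local claim along the end circle, which makes at most $N$ turns. This extends the annulus beyond $s_1$, a contradiction. Taking $H$ large in terms of $C_3,C_4,C_5$, we conclude that
\begin{equation}\label{ends}
a<T-C_3-C_5\quad\text{within distance $1$ of the end of any such annulus.}
\end{equation}

In particular, $z_0$ is not a limit of attached points. Since $t_i+f$ is strictly psh in the nodal pieces, the local maximum principle puts $z_0$ over $V_i$. By \eqref{ends}, if a component of $B$ over a base disk contains a free leaf, then $a\le T+C_5$ on it, and all its leaves with $a\ge T-C_3$ are free.

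Starting from $z_0$, apply the local claim along paths in $V_i\cap\{t_i=T\}$. To change columns, restart at a point of $\nu$ in the overlap whose level is within a constant of $T$. Each path of bounded length lifts to $W$, together with a neighborhood of fixed size. There are at most $N$ sheets, so a bounded number of steps exhausts the lifted component. That component is therefore a shell.

The number of steps, and hence the loss in the lower bound for $a$, depend only on $N$, the charts and $C_5$. We take $C_3$ larger than this loss. Then the shell belongs to an adapted tower to which $z_0$ is attached. This contradiction proves the assertion.

\smallskip
Let now $P$ be the adapted tower to which $z$ is attached, and let $T$ be its height. An annulus of $P$ cannot end while $\phi>3u$, because the limit points would be free. Since $\nu$ is compact, the convex function $\phi$ falls to $3u$, and it is decreasing until then. This gives (i). We also have $\phi(s)\ge T-C_3-C_4s$, which gives (ii) for small $c$.

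While $\phi(s)\ge4u$, the local claim shows that the torus at $(\xi,s)=(\phi(s),s)$ lifts over the annulus. These tori lie in one Reinhardt region, that of the boundary component.

Under the hypothesis of (iii), Lemma \ref{vertical} applies at $z$ in both coordinate directions. Both vertical disks have a neighborhood of fixed size in $W$. By Hartogs' theorem, a bidisk in $(\log x,\log y)$ of radius at least $c''\sqrt r$ lifts to $W$, where $c''$ does not depend on $r$. So the torus through $z$ lifts. It is joined by leaves to the torus at $(\phi(s),s)$, which proves (iii).
\end{proof}

In the situation of Lemma \ref{attach}, we say that $Z$ \emph{marks} $P$ at height $T$. If $T\ge t_*$, the lemma applies to the point given by (ii), for both $i$ and $j$. Using (iii), we obtain:
\begin{equation}\label{walk}
\begin{gathered}
\text{a tower marked at height $T\ge t_*$ is complete,}\\
\text{and its neighbors are marked at heights at least $cT$.}
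\end{gathered}
\end{equation}

\step{4}{A closed family of towers}
We show that there is a nonempty finite family of complete towers which is stable under passing to neighbors.

\emph{Case 1: $t_*(Z)>t_0$ for some $Z$.} There are $t\in[t_*/2,t_*]$ and a continuum $J\subset Z$ over some $U_i$ which lies in $\{\tau\ge t\}$ and has points of depths $t$ and $\Lambda t$. Each point of $J$ has $t_i\ge c\tau$, or lies in a nodal chart and has $t_j\ge c\tau$.

Consider a point of depth $\Lambda t$. In the first case, let $P$ be its tower over $E_i$. In the second, let $P$ be the tower matched with its annulus over $E_j$. For a point of $J$, consider the property of being attached to $P$ if $t_i\ge c\tau$, and to an annulus matched with $P$ if $t_j\ge c\tau$. By Lemma \ref{attach}(iii), the two conditions agree when both apply. The property is locally constant, so it holds on all of $J$.

By \eqref{walk}, the towers at distance at most $n_0+3$ from $P$ are complete, and they are marked at heights at least $c^{n_0+6}\Lambda t$, provided $\Lambda$ is large. A point of depth $t$ is attached to $P$ or to a neighbor of $P$. Its circle lies in $W_1$, so the hypothesis of Lemma \ref{bottom} holds with $2t$ in place of $t$. Hence $b\le C^{n_0+6}t$ for all these towers.

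The constants $c$ and $C$ do not depend on $\Lambda$. We fix $\Lambda$ so large that all these towers have a common level. Then there are at most $n_0$ of them. So they exhaust a connected component of the graph of towers, as required.

\emph{Case 2: $t_*(Z)=t_0$ for all $Z$.} Call a tower \emph{shallow} if $b(P)\le t_0$. There are finitely many shallow towers, each with finitely many neighbors. Remove them from the graph.

By \eqref{walk}, a remaining component which contains a tower marked by $Z$ consists entirely of complete towers marked by $Z$. It is finite, because $Z$ has bounded depth. If it has no shallow neighbor, we are done. Only finitely many components have a shallow neighbor.

We may therefore assume that only finitely many towers are marked at all, as $Z$ varies. Since the depth of $Z$ is unbounded, some of them are marked at unbounded heights. By \eqref{walk}, these form the required family.

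\step{5}{Construction of a puncture}
Take a connected family as in Step 4, and choose one shell in each of its towers. Matched boundary tori lie over points $(t_i,t_j)=(T,s_0)$ and $(s_0,T')$. Join them by the tori over the straight segment, which lies in their Reinhardt region. We obtain a closed connected $3$-manifold $\Sigma$ mapped into $R$.

Choose a real vector field near $E$ with the following properties. It increases $t_i$ on $V_i$. In the nodal pieces it equals $(t_i-s_0)\partial_{t_i}+(t_j-s_0)\partial_{t_j}$. Its trajectories identify a punctured neighborhood of $o$ with the product of the link and an interval. Projection along these trajectories makes $\Sigma$ a finite cover of the link.

Let $X_1\to X_0$ be the corresponding finite normal cover, and let $o_1$ be the point over $o$. Then $\Sigma$ is a graph in $X_1\smallsetminus\{o_1\}$, bounding a neighborhood $D$ of $o_1$. A neighborhood of $\Sigma$ in $X_1$ lifts to $R$. By the Hartogs theorem on normal Stein surfaces, the pull-back of every $F\in\mathcal O(R)$ extends holomorphically to $D$.

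Continue the lift inwards along the trajectories. Suppose that it stops over a point $x_0\ne o$. We get points $z_n$ tending to the boundary of $R$ over $x_0$. By the identity principle, every $F\in\mathcal O(R)$ is bounded on $(z_n)$. We rule this out by an $L^2$ argument as in \cite{FN80}.

Choose a linear projection $\pi:X_0\to\C^2$ which is \'etale at $x_0$. Choose a holomorphic function $f$ with $f(x_0)\ne0$, vanishing at $o$ and on the ramification locus. Then $R'=R\smallsetminus\{f=0\}$ is a Stein unramified domain over a bounded part of $\C^2$. Let $d$ be its boundary distance. Apply H\"ormander's estimate, with weight $d^4|\pi-\pi(z_n)|^{-4}$, to a cut-off function at $z_n$ of radius $d(z_n)/2$. This gives $F_n\in\mathcal O(R')$ with
\[
F_n(z_n)=1,\qquad\int_{R'}|F_n|^2d^4\le Cd(z_n)^2\longrightarrow0 .
\]
By the Banach--Steinhaus theorem, some $F\in\mathcal O(R')$ with $\int|F|^2d^4<\infty$ is unbounded on $(z_n)$. It satisfies $|F|\le Cd^{-4}$. Near each point of $R$ we have $d\ge c|f|^m$, for a fixed $m$. So $f^{4m}F$ extends to $R$ and is unbounded on $(z_n)$, a contradiction.

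Therefore all of $D\smallsetminus\{o_1\}$ lifts to $R$. Over a small punctured neighborhood of $o$, its image is open and proper. So it is a puncture, contrary to the hypothesis. This proves Theorem \ref{local}, and with it Theorem \ref{main}. \qed

\begin{remark}
We have not treated domains with infinitely many sheets. The bound $N$ is used essentially in Section 3, to close up vertical circles and shells and to count towers. The existence of a Stein envelope for \emph{every} open subset of a normal Stein surface therefore does not follow from this paper.
\end{remark}

\end{document}
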